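# A sharp lower bound for planar dimers, and the Vol-Det conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp lower bound, in terms of the Lobachevsky function, for the number of perfect matchings of a planar bipartite graph. Applied to Kauffman states, it proves the Vol-Det conjecture for alternating links with at least 11 crossings in each twist region. It also proves the right-angled form of the conjecture for finite and periodic planar graphs. Finally, it shows that Kashaev's volume conjecture implies the full Vol-Det conjecture.

## 1. Introduction

Write Λ(θ) = −∫₀^θ log|2 sin u| du, and let τ(Γ) be the number of spanning trees of a graph Γ.

### Previous results

Champanerkar, Kofman and Purcell [CKP] made the following conjecture, and showed that its constant cannot be lowered.

**Vol-Det conjecture.** Every hyperbolic alternating link K satisfies vol(K) < 2π log det(K).

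The following was known.

- It holds for knots with at most 16 crossings [CKP], for 2-bridge links and alternating 3-braids [Bur], and for certain families converging to lattices [CKL, CK].
- In general it holds with 28.64 in place of 2π [Sto, EV].
- For diagrams with t twist regions, it holds once the crossing number is exponentially large in t [Bur, EV]. The best threshold is of order 4.2^t, and equals 37,055 crossings for t = 9.
- Champanerkar and Kofman [CK] conjectured a periodic version and proved it for several infinite families of lattices. They noted that it would bound the volume of a periodic right-angled polyhedron by the spanning tree entropy.

The determinant of an alternating link counts perfect matchings of a planar bipartite graph. By Voorhoeve [Voo] and Schrijver [Sch], a d-regular bipartite graph with 2m vertices has at least ((d−1)^{d−1}/d^{d−2})^m perfect matchings. This base is optimal for general graphs. We know of no earlier improvement for planar graphs.

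### New results

For a graph G with edge weights w_e > 0, let Z(G,w) = Σ_M Π_{e∈M} w_e, summed over perfect matchings M. An *angle assignment* on G is a choice of numbers θ_e ≥ 0 on the edges with sum π at every vertex. Multiple edges are allowed.

**Theorem A.** For every finite planar bipartite graph G, all positive weights w and every angle assignment θ,

$$\pi\log Z(G,w)\ \ge\ \sum_e\big(\Lambda(\theta_e)+\theta_e\log w_e\big).$$

In particular, a d-regular planar bipartite graph with 2m vertices has at least exp(m·dΛ(π/d)/π) perfect matchings. The base is 1.3813… for d = 3 and 1.7916… for d = 4, and both values are optimal.

Schrijver's bases are 4/3 and 27/16. For w_e = 2 sin θ_e, the right-hand side is π times Kenyon's formula for the free energy of an isoradial lattice [Ken].

**Theorem B.** Let K be a hyperbolic link with a prime, twist-reduced alternating diagram. If every twist region has at least 11 crossings, then

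$$\operatorname{vol}(K)<2\pi\log\det(K).$$

If every twist region has at least 2 crossings, then vol(K) < 4π log det(K).

This is a condition on each twist region, and it is met with 11t crossings. The earlier criteria constrain only the total number of crossings, but need exponentially many.

Every 3-connected planar graph Γ has a right-angled ideal polyhedron P_Γ whose 1-skeleton is the medial graph of Γ [BS]. The quantity 2 vol(P_Γ) is the right-angled counterpart of the volume of the alternating link with Tait graph Γ.

**Theorem C.**

(a) Every 3-connected planar graph Γ satisfies vol(P_Γ) < π log τ(Γ).

(b) Let 𝒢 be a biperiodic plane graph such that 𝒢 and its dual are realised by a periodic orthogonal circle pattern. Let v be the volume of the corresponding right-angled polyhedron and z the spanning tree entropy of 𝒢, both per fundamental domain. Then v ≤ πz.

Part (b) is the right-angled inequality predicted in [CK]. Equality holds for the square, triangular and hexagonal lattices [CK]. Belletti [Bel] proved that a convex hyperbolic polyhedron with 1-skeleton Γ has volume at most vol(P_Γ). So by (a), every such polyhedron has volume less than π log τ(Γ).

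**Theorem D.** The Kashaev invariants of a hyperbolic alternating link K satisfy

$$|\langle K\rangle_N|\le\det(K)^{N-1}\quad(N\ge2),\qquad \limsup_{N\to\infty}\frac{2\pi}{N}\log|\langle K\rangle_N|<2\pi\log\det(K).$$

Kashaev's volume conjecture [Kas] says that (2π/N) log|⟨K⟩_N| tends to vol(K). Hence it implies the Vol-Det conjecture for K. The earlier general bound on this growth rate is linear in the crossing number [GL].

We do not prove the Vol-Det conjecture unconditionally for all alternating links.

### Method

Kalfagianni and Lee [KL] relate crosscap numbers to the Jones polynomial. They place a Kauffman state surface in the angled polyhedra of an augmented link, and count angles to get a lower bound of t/3.

We use the same route to relate volume to det(K) = |J_K(−1)|. We read the angles of those polyhedra as a *fractional* Kauffman state, and an angle count again gives t/3 (Lemma 4). Theorem A converts one fractional state into exponentially many actual states.

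Theorem A uses the web evaluation of Murakami, Ohtsuki and Yamada [MOY], written with two-coloured cycles as in [Rob]. The link between webs and tuples of matchings appears in [FLL, DKS], and in quantum form in [DKOPT]. We evaluate at level one, where the sl_n theory is well known to be abelian, and then apply the triangle inequality. Section 2 does not rely on these papers.

We use three standard facts [Thu, Ch. 7].

- **(L1)** Λ is odd, π-periodic and concave on [0, π/2]. Also Λ(0) = Λ(π/2) = 0 and |Λ| < 1.
- **(L2)** Λ(2u) = 2Λ(u) − 2Λ(π/2 − u).
- **(L3)** If α, β, γ ≥ 0 have sum π, then Λ(α) + Λ(β) + Λ(γ) ≥ 0.

## 2. Proof of Theorem A

Fix n ≥ 2. Put N = n+1, q = e^{iπ/N} and

$$[k]=\frac{\sin(k\pi/N)}{\sin(\pi/N)},\qquad [k]!=[1]\cdots[k],\qquad t_a=q^{2a-n-1}\quad(1\le a\le n).$$

The t_a are distinct, t_{a+1} = q²t_a, and

$$\sum_a t_a=\sum_a t_a^{-1}=[n]=1.\tag{1}$$

A *web* W is an n-regular bipartite graph embedded in the oriented sphere, with edges directed from black to white. A *colouring* is a proper edge colouring by 1, …, n. Fix a base point o ∉ W.

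For i < j, the edges coloured i or j form disjoint simple closed curves, the *ij-cycles*. Orient each one along its i-edges, and hence against its j-edges. Give it sign +1 if o lies on its right, and −1 if o lies on its left. Let r_{ij} be the sum of these signs. The *weight* of the colouring is q^{Σ_{i<j} r_{ij}}, and ⟨W⟩ is the sum of the weights of all colourings.

**Lemma 1.** A web with 2m vertices has ⟨W⟩ = ([n]!)^m.

*Proof.* **Step 1: swaps.** Exchange the colours a and a+1 on one (a,a+1)-cycle. This reverses the sign of that cycle. We claim that the sum of all the r_{ij} other than r_{a,a+1} does not change.

Put o at infinity. Draw the edges smoothly, with distinct tangent directions at each vertex. By the theorem of turning tangents, 2πr_{ij} is the total turning of the i-edges, minus that of the j-edges, plus one exterior angle at each vertex. That angle depends only on the ordered pair (i-edge, j-edge) at the vertex.

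So for j > a+1, the sum r_{a,j} + r_{a+1,j} depends only on the set of j-edges and the set of edges coloured a or a+1. The same holds for r_{j,a} + r_{j,a+1} when j < a. This proves the claim.

In particular, suppose that e has colour a and that o lies in the face on the left of e. Then the swap on the (a,a+1)-cycle through e multiplies the weight by q².

**Step 2: the base point is irrelevant.** Let o lie in the face on the left of e. By Step 1, the colourings in which e has colour a have total weight c·t_a, with c independent of a.

Move o across e. Of the cycles through e, n−a change sign from −1 to +1, and a−1 change the other way. The weight is multiplied by t_a^{−2}. By (1), ⟨W⟩ is unchanged.

**Step 3: surgery.** Let e = (b→w) and f = (b′→w′) be distinct edges. Suppose an arc in a face of W joins them and meets both from the left. Surgery along the arc gives a web W′, with e and f replaced by e′ = (b→w′) and f′ = (b′→w). We claim that ⟨W′⟩ = ⟨W⟩.

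Put o at the midpoint of the arc. It lies on the left of e and f, and on the right of e′ and f′. Let A_{ab} be the total weight of the colourings of W in which e and f have colours a and b. We first show that there are constants x, y with

$$A_{ab}=x\,t_at_b+y\,\delta_{ab}\,t_a.\tag{2}$$

If b ∉ {a, a+1}, Step 1 gives A_{a+1,b} = q²A_{ab} and A_{b,a+1} = q²A_{ba}. So A_{ab}/(t_a t_b) is constant on {a < b}, and constant on {a > b}.

If e and f have the colours a and a+1 in some order, they lie on different (a,a+1)-cycles. Otherwise o would lie on both sides of one simple closed curve. Write A_{aa} = U + V. Here U counts the colourings in which e and f lie on different (a,a+1)-cycles, and V counts the rest. Step 1 gives

$$A_{a+1,a}=A_{a,a+1}=q^2U,\qquad A_{a+1,a+1}=q^4U+q^2V.$$

Thus the two constants have a common value x, and U = x t_a². Moreover A_{a+1,a+1} − x t_{a+1}² = q²(A_{aa} − x t_a²). This proves (2).

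The same argument, with left and right exchanged, gives for W′

$$A'_{ab}=x'\,t_a^{-1}t_b^{-1}+y'\,\delta_{ab}\,t_a^{-1}.$$

The colourings counted by A_{aa} and A′_{aa} correspond bijectively. For j > a, the surgery does one of two things. It turns one aj-cycle of sign −1 into two of sign +1, or it turns two of sign −1 into one of sign +1. Either way r_{aj} increases by 3. Likewise r_{ja} decreases by 3 for j < a.

Hence A′_{aa} = t_a^{−3}A_{aa}, that is,

$$x't_a^{-2}+y't_a^{-1}=y\,t_a^{-2}+x\,t_a^{-1}\qquad\text{for all }a.$$

There are at least two distinct t_a, so x′ = y and y′ = x. By (1), ⟨W⟩ = x + y = ⟨W′⟩.

**Step 4: induction on m.** If m = 1, the web consists of n parallel edges, and

$$\langle W\rangle=\sum_{\sigma\in S_n}q^{\binom n2-2\operatorname{inv}(\sigma)}=[n]!.\tag{3}$$

The evaluation is multiplicative over components, so let W be connected with m > 1. Choose a maximal bundle of parallel edges from some b to some w, in which consecutive edges bound bigon faces. It has fewer than n edges.

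Let g be its rightmost edge. The face on the right of g is not a bigon. The two edges next to g along this face are therefore distinct, and both have the face on their left. Surgery on them, along an arc parallel to g, enlarges the bundle. Repeating this eventually disconnects the web, and the induction hypothesis applies. ∎

Put s(k) = Π_{j=1}^k 2 sin(πj/N). Then s(n) = N.

**Proposition 2.** Let G be a planar bipartite graph with 2m vertices, and let n = N−1 ≥ 1. Let k_e ≥ 0 be integers with sum n at each vertex. Let C(k) be the number of ordered n-tuples of perfect matchings that use each edge e exactly k_e times. Then

$$C(k)\ \ge\ \frac{N^m}{\prod_e s(k_e)}.$$

*Proof.* For n = 1 both sides equal 1. For n ≥ 2, replace each edge e by a thin bundle of k_e parallel edges. This gives a web W. Put o outside the bundles.

A colouring of W consists of a tuple counted by C(k), together with an ordering of the colours in each bundle. Changing the orderings affects only the signs of the two-edge cycles inside bundles, since all other cycles move by isotopies avoiding o. As in (3), the sum over the orderings for a fixed tuple is Π_e [k_e]! times a number of modulus one.

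Lemma 1 and the triangle inequality give ([n]!)^m ≤ C(k) Π_e [k_e]!. Finally, [k]! = s(k)/(2 sin(π/N))^k and Σ k_e = nm. ∎

*Proof of the inequality in Theorem A.* Comparing a sum with an integral gives, uniformly in 0 ≤ k < N,

$$\log s(k)=-\frac N\pi\,\Lambda\!\left(\frac{\pi k}{N}\right)+O(\log N).\tag{4}$$

Suppose first that all θ_e/π are rational. Choose n so that all k_e = nθ_e/π are integers. Then

$$Z(G,w)^n\ \ge\ C(k)\prod_e w_e^{k_e}\ \ge\ \prod_e\frac{w_e^{k_e}}{s(k_e)}.$$

Take logarithms, divide by n, and let n → ∞ using (4). The vectors θ/π form a rational polytope, so the general case follows by continuity. For a d-regular graph, take θ_e = π/d and w_e = 1. ∎

We also need a version with boundary. A *patch* of a plane bipartite lattice with straight edges is the subgraph H induced on the vertices in a bounded convex region. Let ∂H be the set of its vertices that have a neighbour outside H. Let Z′(H) count the matchings of H that cover every vertex not in ∂H.

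**Corollary 3.** For any angle assignment on the lattice,

$$\sum_{e\in H}\Lambda(\theta_e)\le\pi\log Z'(H)+|\partial H|.$$

*Proof.* Take a mirror copy of H with the colours exchanged. Join each vertex of ∂H to its mirror image by an edge carrying the missing angle. This double is planar and bipartite, and it has at most Z′(H)² perfect matchings. Apply the inequality just proved, and use |Λ| < 1. ∎

*Optimality in Theorem A.* Let H be a large round patch, with m vertices, of the hexagonal lattice (d = 3) or the square lattice (d = 4). Double it, using enough parallel joining edges to make the result d-regular. The double has 2m vertices and at most d^{|∂H|} Z′(H)² perfect matchings.

The dimer entropy of these lattices is h = dΛ(π/d)/π per dimer [CoKP, KOS], so log Z′(H) = hm/2 + o(m). The double therefore has at most e^{hm+o(m)} perfect matchings. ∎

## 3. Kauffman states and right-angled polyhedra

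Let D be a connected link diagram with c crossings. Choose a *root edge* of D, and call the two regions beside it the *root regions*. The planar bipartite graph G(D) has as vertices the c crossings and the c non-root regions. It has one edge for each corner of a non-root region.

Its perfect matchings are the Kauffman states [Kau]. They correspond to spanning trees of a Tait graph Γ of D. Given a tree and its dual tree, match each region to the first edge on its path to a root region. So G(D) has τ(Γ) perfect matchings. If D is alternating, this number is det(K).

**(S)** If D is reduced and prime, every edge of G(D) lies in a Kauffman state.

Indeed, both Tait graphs are then 2-connected. Let R be a non-root region and y a crossing on it. In the Tait graph containing R, add the edge y to a spanning tree of the complement of R. Then R is a leaf, so it is matched to y.

Now let P be a right-angled ideal polyhedron in the upper half-space, with a vertex at ∞. Let R be a non-vertical face and ε an edge of R. Write 2φ(ε,R) for the angle of the arc that ε cuts off the boundary circle of R. Put φ(ε,R) = 0 when R is vertical. Then

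$$\sum_{\varepsilon\subset R}\varphi(\varepsilon,R)=\pi,\qquad \varphi(\varepsilon,R)+\varphi(\varepsilon,R')=\frac\pi2,\qquad \operatorname{vol}(P)=\sum_{(\varepsilon,R)}\Lambda(\varphi(\varepsilon,R)).\tag{5}$$

The first identity holds for non-vertical faces R. The second holds for the two faces at a non-vertical edge ε, because their circles are orthogonal. The third is Milnor's formula for the cone from ∞ over an ideal polygon [Thu, Ch. 7], summed over the faces.

## 4. Proof of Theorem B

Let D be the given diagram. It has t ≥ 2 twist regions, since K is hyperbolic. Suppose the twist region v has a_v ≥ a ≥ 2 crossings.

Collapse each twist region to a vertex, obtaining a 4-valent graph D̄. Each vertex v has two *side* regions, which run along the twist, and two *end* regions. Choose a root edge in D̄.

### The determinant

A twist region v has a_v crossings and a_v − 1 bigons. In a Kauffman state, exactly one of these crossings is not matched to one of the bigons. That crossing determines how the others are matched. It can be matched to a given side region in a_v ways, and to a given end region in one way. Therefore

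$$\det(K)=Z(G(\bar D),w),\tag{6}$$

where w = a_v on the side corners at v and w = 1 on the end corners.

### The augmented link

Add a crossing circle around each twist region. We use the following standard description [Lac, Appendix], [FP], [Pur].

- The augmented link is hyperbolic. Its complement consists of two copies of a right-angled ideal polyhedron P, whose faces are checkerboard coloured white and shaded.
- The white faces correspond to the regions of D̄. Their circles form a circle packing whose nerve is a triangulation of the sphere. The shaded faces correspond to the triangles of the nerve.
- The nerve has a *strand edge* dual to each edge of D̄. For each v it has one further edge, joining the two side regions.
- Each v gives two triangles. Each consists of both side regions and one end region, which we call its *apex*.

So there are 2t triangles, and the two strand edges of a triangle are those at its apex. The complement of K is a Dehn filling of the complement of the augmented link. Hence vol(K) < 2 vol(P) by [Thu, Ch. 6].

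Put the ideal vertex corresponding to the root edge at ∞. The two root circles become parallel lines, and the other white circles are round.

For a triangle σ and a vertex R of σ, put α(σ,R) = 2φ(ε,R), where ε is the edge of P between the faces σ and R. When all three circles are round, this is the angle at R in the triangle formed by their centres. It is 0 when R is a root. The two triangles containing both roots have angles 0, 0, π.

By (5), the angles sum to π in each triangle and to 2π around each non-root region. Also vol(P) = A + B, where

$$A=\sum_{(\sigma,R)}\Lambda\!\left(\frac{\alpha(\sigma,R)}2\right),\qquad B=\sum_{(\sigma,R)}\Lambda\!\left(\frac\pi2-\frac{\alpha(\sigma,R)}2\right).$$

Let α_σ be the apex angle of σ. Put x_σ = (π − α_σ)/2, which is half the sum of the other two angles. Put X = Σ_σ x_σ.

In G(D̄), split each side edge at v into two parallel edges of weight a_v/2. This does not change Z. The edges now correspond to the pairs (σ,R) with R not a root, and θ = α/2 is an angle assignment. Theorem A and (6) give

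$$\pi\log\det(K)\ \ge\ A+X\log(a/2).\tag{7}$$

By (L2) and (L3), A − B = ½ Σ Λ(α(σ,R)) ≥ 0. So vol(K) < 2(A+B) ≤ 4A ≤ 4π log det(K). This is the second assertion of Theorem B.

### The angle count

**Lemma 4.** X ≥ πt/3.

*Proof.* We must show that the average apex angle is at most 2π/3.

Suppose two triangles share a strand edge RR′ and have apexes R and R′ respectively. We claim that their apex angles satisfy

$$\alpha+\alpha'\le\pi.\tag{8}$$

This is clear if R or R′ is a root. Otherwise let their radii be r and r′. Let r″ ≤ ∞ be the third radius in the triangle with apex R. Then

$$\tan^2\frac\alpha2=\frac{r'r''}{r(r+r'+r'')}\le\frac{r'}{r},$$

where the middle term is read as a limit if r″ = ∞. Similarly tan²(α′/2) ≤ r/r′. This proves (8).

Around each region R, group the triangles with apex R into maximal runs of consecutive triangles. The apex angles in a run have sum at most 2π. A run that surrounds R has at least three triangles, so its average is at most 2π/3.

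Call the other runs *open*. An open run with apex angles α₁, …, α_k satisfies

$$\sum_{i=1}^k\alpha_i\ \le\ \frac23(\alpha_1+\alpha_k)+\frac{2\pi}3(k-1).\tag{9}$$

For k = 1 this is trivial. For k = 2 and for k ≥ 4 it follows from Σα_i ≤ 2π. For k = 3 it reads ⅓Σα_i + ⅔α₂ ≤ 4π/3, which holds because also α₂ ≤ π.

Each end of an open run around R is a strand edge RR′. The triangle beyond that edge has apex R′, so it ends an open run around R′. Thus the ends of open runs are paired off.

If there are ρ open runs, (8) shows that the sum of α₁ + α_k over all of them is at most πρ. Summing (9), the total apex angle of the open runs is at most

$$\frac{2\pi}3\Big(\rho+\sum(k-1)\Big)=\frac{2\pi}3\sum k.\qquad∎$$

### Conclusion

Let σ have angles α_σ, β, γ, and write x = x_σ. By concavity and (L2), its contribution to B is

$$\Lambda(x)+\Lambda\!\left(\frac{\pi-\beta}2\right)+\Lambda\!\left(\frac{\pi-\gamma}2\right)\le\Lambda(x)+2\Lambda\!\left(\frac{\pi-x}2\right)=2\Lambda\!\left(\frac x2\right).$$

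Let u = X/(4t) be the mean of the numbers x_σ/2. By concavity again, B ≤ 4tΛ(u) = XΛ(u)/u.

Lemma 4 gives u ≥ u₀ = π/12, and Λ(u)/u is decreasing on (0, π/2]. On [0, u₀] we have sin y ≥ y sin(u₀)/u₀, and integrating gives Λ(u₀)/u₀ ≤ 1 − log(2 sin u₀). Therefore

$$\frac BX\ \le\ 1-\log\!\left(2\sin\frac\pi{12}\right)<1.66<\log\frac{11}2.$$

For a ≥ 11, (7) now gives π log det(K) ≥ A + B = vol(P) > vol(K)/2. ∎

## 5. Proof of Theorem C

Checkerboard colour the faces of the right-angled polyhedron. Direct each edge so that a black face lies on its left. Each vertex then has two incoming edges, opposite each other. So each corner of a face is bordered by exactly one incoming edge.

Give the corner of R at the head of ε the angle θ = φ(ε,R). By (5), these angles sum to π in each non-vertical face. They also sum to π at each vertex whose two incoming edges are non-vertical. The sum of the values Λ(θ) is the volume.

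### The finite case

Put a vertex x of P_Γ at ∞. Four faces are vertical, and the others project to a tiling of a rectangle. The four vertical edges end at the corners of the rectangle. Two of them point away from x, to corners u and u′. The angle sum is π/2 at u and u′, and π at all other finite vertices.

Let G′ be the incidence graph of the finite vertices and the non-vertical faces. Add one extra vertex outside the rectangle, joined to u and u′ by edges of angle π/2. This is a planar bipartite graph with an angle assignment. Since Λ(π/2) = 0, Theorem A gives

$$\operatorname{vol}(P_\Gamma)\le\pi\log(Z_u+Z_{u'}).$$

Here Z_u counts the perfect matchings of G′ that match the extra vertex to u, and similarly for u′.

Regard the 1-skeleton of P_Γ as a link projection with Tait graph Γ. Let R and R′ be the faces containing the edge xu. Take the opposite edge at x as the root edge, so that the other two vertical faces are the root regions.

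Each matching counted by Z_u gives two Kauffman states: remove the extra vertex, and match {x, u} with {R, R′} in either order. These states are all distinct. The face R has a third vertex, so by (S) some state does not arise in this way.

Hence 2Z_u < τ(Γ), and likewise 2Z_{u′} < τ(Γ). This proves (a).

### The periodic case

Now there are no vertical faces. Join the centre of each circle to the ideal vertices on it. This gives a plane bipartite lattice whose vertices are the vertices, faces and edges of 𝒢. The angles above form a periodic angle assignment on it.

Let H be the patch in a parallelogram of L × L fundamental domains. Corollary 3 gives

$$L^2v\le\pi\log Z'(H)+O(L).\tag{10}$$

Consider a matching counted by Z′(H). Let F be the set of edges of 𝒢 matched to vertices of 𝒢, and F* the set of edges matched to faces.

We claim that F is a forest. If F contained a cycle, the vertices of that cycle would be matched to its edges. By Euler's formula, the cycle would enclose an odd number of vertices of the bipartite lattice. All of these lie in H ∖ ∂H, and they could be matched only to one another. This is impossible. In the same way, F* is a forest in the dual graph.

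The set F and the set of unmatched vertices of H together determine F*. They then determine the matching, because a forest has at most one perfect matching. There are 2^{O(L)} choices for the set of unmatched vertices.

Let Γ_L be the connected graphs, made of L × L fundamental domains, that define z = lim L^{−2} log τ(Γ_L). For a fixed C, a translate of Γ_{L+C} contains every possible F. All but O(L) of its vertices are matched, so F is a spanning forest of it with O(L) components.

Every such forest comes from a spanning tree by deleting O(L) of its O(L²) edges. Hence

$$Z'(H)\le\tau(\Gamma_{L+C})\,e^{O(L\log L)}.$$

Insert this in (10), divide by L², and let L → ∞. This proves (b). ∎

## 6. Proof of Theorem D

Let D be a reduced prime alternating diagram of K with c crossings. Let Φ(D) be the maximum of Σ_e Λ(θ_e) over all angle assignments on G(D).

**Lemma 5.** Φ(D) < π log det(K).

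*Proof.* The function Λ(u) + u log u vanishes at 0 and has second derivative 1/u − cot u > 0 on (0, π). So it is strictly superadditive on positive arguments. Binary entropy is at most log 2, and it follows that

$$\Lambda(\alpha)+\Lambda(\beta)<\Lambda(\alpha+\beta)+(\alpha+\beta)\log2\qquad(\alpha,\beta\ge0,\ \ 0<\alpha+\beta\le\pi).\tag{11}$$

The case αβ = 0 of (11) is immediate.

Take a maximising assignment θ. Let x be a crossing at one end of the root edge. In G(D) it has exactly two neighbours R and R′. These regions share an edge of D running from x to another crossing y.

Contract the two edges of G(D) at x. This preserves planarity, bipartiteness and the number of perfect matchings. The remaining angles still form an angle assignment. The sum ΣΛ(θ_e) is unchanged, because Λ(u) + Λ(π−u) = 0.

The edges yR and yR′ are now parallel. Call their angles α and β. If α + β > 0, replace them by one edge of weight 2 and angle α + β, and apply (11) and Theorem A. If α + β = 0, delete them and apply Theorem A. By (S), the deletion strictly reduces the number of perfect matchings. ∎

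We now recall Kashaev's state sum [MM], in the form given in [Yok, §3] and [Oht, §2]. Cut D open at the root edge, so that the root regions are unbounded. Arrange that both strands point downwards at every crossing.

A term of the sum labels the ends of the edges by elements of ℤ/N, with label 0 at the two free ends. Along an edge whose tangent makes ρ anticlockwise turns, the label drops by ρ.

Suppose a crossing has labels i, j, k, l at its top left, top right, bottom left and bottom right. Its top, right, bottom and left corners receive the residues k_e ∈ {0, …, N−1} of

$$i-j,\qquad j-l,\qquad l-k-1,\qquad k-i.$$

The crossing has weight zero unless these four residues sum to N−1. In that case its weight has modulus N/Π s(k_e). All other factors in the term have modulus one.

The next observation is Yokota's [Yok, Lemma 2]. We include the argument for a general diagram. Walk anticlockwise around a bounded region. At each corner, k_e is congruent to the incoming label minus the outgoing label, less 1 if the corner is a bottom corner. Therefore

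$$\sum_e k_e\equiv-\sum\rho-\#\{\text{bottom corners}\}\equiv-1\pmod N,$$

where each ρ is measured in the direction of the walk. The last congruence holds because Σρ + #{bottom corners} is the signed number of times the tangent points left, which is 1.

So each of the c bounded regions has Σk_e ≥ N−1. In a nonzero term, the total over all corners is c(N−1). Hence each bounded region has sum exactly N−1, and all corners of the root regions have k_e = 0.

Thus k satisfies the hypothesis of Proposition 2 for G(D). Since D is connected, k determines the labels. Consequently

$$|\langle K\rangle_N|\ \le\ \sum_k\frac{N^c}{\prod_e s(k_e)}\ \le\ \sum_kC(k)\ =\ \det(K)^{N-1}.$$

The first sum has at most N^{4c} terms. By (4), each term is at most exp(NΦ(D)/π + o(N)), uniformly in k. With Lemma 5 this gives

$$\limsup_{N\to\infty}\frac{2\pi}N\log|\langle K\rangle_N|\ \le\ 2\Phi(D)\ <\ 2\pi\log\det(K).\qquad∎$$

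By Lemma 5, the full Vol-Det conjecture would follow from the geometric inequality vol(K) ≤ 2Φ(D). The volume conjecture predicts this inequality, and it remains open.
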